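# Refined topological recursion on mirror curves and a refined remodeling theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We define a two-parameter residue recursion on the classical mirror curve of any toric Calabi–Yau threefold glued from strips. The curve may have any genus and any degree. We prove that the recursion computes the refined topological string to all orders in $\epsilon_1,\epsilon_2$, reduces to logarithmic topological recursion when $\epsilon_1+\epsilon_2=0$, and satisfies special geometry. It follows that the WKB periods of the quantum mirror curve compute the Nekrasov–Shatashvili free energy.

## 1. Introduction

**What was known.** The remodeling conjecture [BKMP], proved in [EO2, FLZ], says that topological recursion [EO1] on the mirror curve computes the topological string on a toric Calabi–Yau threefold. The refined topological string [IKV] has two parameters $\epsilon_1,\epsilon_2$ and records the spins of 5d BPS states. The remodeling theorem covers only $\epsilon_1+\epsilon_2=0$.

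Banerjee, Hock and Marchal [BHM] computed the unrefined free energies of strips by a residue formula. They noticed that inserting $\epsilon_1,\epsilon_2$ by hand gives the refined answer, and asked how to modify the recursion so that it produces refined invariants. The best results I know on this question are the following.

- The $\beta$-deformed recursion of [CE] has been made rigorous for curves of degree two with meromorphic $x,y$ [KO, O]; see [FO] for its current state. The $\beta$-deformed Chern–Simons matrix model does not reproduce the refined vertex [BMS].
- The refined vertex and refined strips can be written as matrix integrals [EK].
- Instanton sums give the mirror curve at leading order [NO, NP], and a difference equation at $\epsilon_2=0$ [NPS]. That its WKB periods compute the free energy was proposed in [MM, ACDKV]. Related results for genus one mirror curves are proved in [GZ].
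- Refined holomorphic anomaly equations hold for local $\mathbb P^2$ [BS]. That paper notes the lack of a conceptual definition of the refined higher genus B-model.

**What is new.** We construct a refined recursion on the undeformed mirror curve (Theorem 1). We prove that it computes all refined correlators and free energies, and that these converge on one common domain (Theorem 2). We identify its unrefined limit (Theorem 3). We prove special geometry in both parameters (Theorem 4), and deduce the proposal of [MM, ACDKV] for these geometries (Corollary 5).

**Scope.** We treat all convex toric diagrams glued from strips. These are the ones with a preferred direction, to which the refined vertex applies. They include strips, local $\mathbb F_0,\mathbb F_1,\mathbb F_2$, the $Y^{p,q}$ geometries, and resolutions of $\mathbb C^3/(\mathbb Z_n\times\mathbb Z_n)$. Local $\mathbb P^2$ is not included. The refined partition function is taken in Nekrasov's form. Its comparison with stable maps is a separate conjecture [BS], which is not addressed here. All series in $\epsilon_1,\epsilon_2$ are formal.

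**Borrowed ideas.** The loop equations are Nekrasov's $qq$-character identities [N, KP], which we reprove in the form needed. Such identities were used for asymptotics in [BGG]. Taking residues at the marked points follows [CE, KO].

## 2. Definitions and results

Put $X=e^x$, $\partial=d/dx$, and
$$\operatorname{sh}x=e^{x/2}-e^{-x/2},\quad S(x)=\frac{\operatorname{sh}x}{x},\quad L=\log\operatorname{sh},\quad h=\epsilon_1\epsilon_2,\quad \epsilon=\frac{\epsilon_1+\epsilon_2}2 .$$
Let $\mathsf D=S(\epsilon_1\partial)S(\epsilon_2\partial)$ and $G=-\mathsf DL''=\mathsf D\operatorname{sh}^{-2}$. Then
$$\mathcal G(x):=e^{hG(x)}=\frac{\operatorname{sh}(x+\epsilon-\epsilon_1)\operatorname{sh}(x+\epsilon-\epsilon_2)}{\operatorname{sh}(x+\epsilon)\operatorname{sh}(x-\epsilon)} .$$
The *degree* of a term is its degree in $(\epsilon_1,\epsilon_2)$. Thus $h^g\epsilon^s$ has degree $2g+s$.

### 2.1 Mirror curves

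Fix $N\ge1$ and integers $\ell_k\le r_k$ for $0\le k\le N$. Assume that $\ell$ is convex, $r$ is concave, and the $n_k=r_k-\ell_k$ are not all zero. Then $n_k\ge1$ for $0<k<N$. The toric diagram has rows $[\ell_k,r_k]$, and the mirror curve $\Sigma$ is the compactification of
$$P(X,Y)=\sum_{k=0}^N(-1)^kT_k(X)Y^{N-k}=0,\qquad T_k\in\operatorname{span}(X^{\ell_k},\dots,X^{r_k}).$$
Let $\mathcal M$ be the Zariski open set of $P$ with this Newton polygon such that $\Sigma$ is smooth and transverse to the toric boundary, and $T_0T_N\operatorname{Disc}_YP$ has only simple zeros in $\mathbb C^*$.

Let $\tilde\Sigma$ be the compact curve of points $p=(X,Y_1,\dots,Y_N)$, where the $Y_i$ are the roots of $P$ in some order. Let $\tilde\Sigma^\circ$ be its part over $\mathbb C^*$ minus those zeros. Put
$$\pi_i(p)=(X,Y_i)\in\Sigma,\qquad y_k=T_0Y_1\cdots Y_k .$$

**Large radius.** For each $k$ take $n_k$ labels $v$ of *colour* $k(v)=k$. Choose numbers $b_k$, and numbers $a_v$ distinct modulo $2\pi\mathrm i$. Put $m_k=(\ell_k+r_k)/2$ and
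$$T_k^0=e^{b_k+m_kx}\prod_{k(v)=k}\operatorname{sh}(x-a_v),\qquad q_k=e^{b_{k-1}-2b_k+b_{k+1}}\quad(0<k<N).$$
Choose small disjoint closed discs $D_v$ around the $a_v$. Let $\Omega$ be their complement in $\mathbb P^1$, and let $A_v\subset\Omega$ be a circle around $D_v$.

Suppose $q$ is small and $e^{-b_k}T_k$ is close to $e^{-b_k}T_k^0$. By convexity, $\xi_k=T_{k-1}T_{k+1}/T_k^2$ is uniformly small on $\Omega$. By the implicit function theorem, the roots can be ordered so that $y_k/T_k$ is a convergent power series in the $\xi_j$ with constant term $1$. This lifts $\Omega$ to $\tilde\Sigma$. We call the lift the *physical sheet*.

Over $D_v$, with $0<k=k(v)<N$, the same theorem applies to the unknowns $y_j$ ($j\ne k$) and $y_k+y_{k-1}y_{k+1}/y_k$. They are holomorphic and close to $T_j$ and $T_k$. So there are two simple branch points in $D_v$, exchanging $Y_k$ and $Y_{k+1}$.

Hence $P\in\mathcal M$ and $\tilde\Sigma$ is connected. The curve $\Sigma$ consists of $N$ spheres, with the $k$th joined to the next by $n_k$ necks. Omit one label of each colour $0<k<N$, and let $\mathcal A$ be the set of remaining labels of these colours. The cycles $\pi_{k(v)}A_v$, $v\in\mathcal A$, form a system of $A$-cycles. Let $\theta_v$ be the dual holomorphic differentials and $B$ the normalized Bergman kernel.

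The *mirror map* $(a,b)\mapsto P$ is defined by $T_0=T_0^0$, $T_N=T_N^0$ and
$$\oint_{A_v}\log\frac{y_k}{T_k^0}\,dx=0\quad(k(v)=k),\qquad \frac{y_k}{T_k^0}\Big|_{X=\infty}=1. \tag{1}$$
The first condition says $2\pi\mathrm i\,a_v=\oint_{A_v}x\,d\log Y_k$ for $0<k<N$. At $q=0$ these conditions fix the zeros and leading coefficient of $T_k$. So they have a unique nearby solution $e^{-b_k}T_k$, holomorphic in $q$.

Fix a point $p_*\in\tilde\Sigma^\circ$ on the physical sheet, outside the circles. A *marked curve* is any $P\in\mathcal M$ with cycles $A_v$ and a point $p_*$ obtained from these by continuous transport, keeping $X(p_*)$ off the projections of the cycles.

### 2.2 The recursion

We construct series $W_n=\sum_{g,s\ge0}h^g\epsilon^sW_{g,s,n}$. Their arguments are coloured points $(p,j)$, with $p\in\tilde\Sigma$ and $0\le j\le N$. The initial datum is
$$W_{0,0,1}(p,j)=\log y_j .$$
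Every other $W_{g,s,n}$ vanishes if one of its colours is $0$ or $N$.

For $I\subset\{1,\dots,N\}$ with $|I|=k$, put $Y_I=\prod_{i\in I}Y_i$ and
$$\nu_j(I)=\mathbf 1_{j\in I\cup\{0\}}-\mathbf 1_{j+1\in I},\qquad d_j(I)=|I\,\triangle\,\{1,\dots,j\}|,$$
$$\Lambda_I(p)=\sum_{j=0}^N\nu_j(I)\,e^{-d_j(I)\epsilon\partial}(p,j),\qquad G_I^j(x)=\sum_dG(x-d\epsilon).$$
The last sum runs over $d=|k-j|+1,\,|k-j|+3,\dots,d_j(I)-1$. Putting $\Lambda_I(p)$ into an argument of $W_n$ means taking this linear combination of Taylor shifts in that argument.

For $J=((p_1,j_1),\dots,(p_n,j_n))$, take variables $u_\alpha$ with $u_\alpha^2=0$. For $J'\subset J$ let $u_{J'}$ be the corresponding product. Define
$$E_k(p;J)=[u_J]\sum_{|I|=k}\exp\Big(\sum_\alpha u_\alpha G_I^{j_\alpha}(x-x_\alpha)+\sum_{\substack{m\ge1\\ J'\subset J}}\frac{h^{m-1}u_{J'}}{m!}W_{m+|J'|}\big(\Lambda_I(p)^{\times m},J'\big)\Big). \tag{2}$$

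Fix $(g,s,n)\ne(0,0,0)$ and put $w_i=W_{g,s,n+1}((p,i),J)-W_{g,s,n+1}((p,i-1),J)$. Then
$$[h^g\epsilon^s]E_k=T_0\sum_{|I|=k}Y_I\sum_{i\in I}w_i+R_k, \tag{3}$$
where $R_k$ involves only $W_{g',s',n'}$ with $2g'+s'+n'\le 2g+s+n$. Set
$$\rho_i=\frac{\sum_{k=1}^{N-1}(-1)^kR_kY_i^{N-k}}{Y_i\,\partial_YP(X,Y_i)}\,dx .$$

**Definition.** For distinct $p_\alpha$ near $p_*$, the *refined recursion* is
$$\boxed{\;w_i\,dx=\rho_i-\pi_i^*\eta,\qquad \eta(z)=\sum_{\alpha,l}\operatorname*{Res}_{p=p_\alpha}\rho_l(p)\int_o^{\pi_l(p)}\!B(z,\cdot)+\sum_{v\in\mathcal A}\theta_v(z)\oint_{A_v}\rho_{k(v)}.\;} \tag{4}$$

The paths of integration avoid the $A$-cycles. Lagrange interpolation gives $\sum_l\rho_l=0$, so the base point $o$ drops out. The trace of $\eta$ is then holomorphic on $\mathbb P^1$, so $\sum_iw_i=0$, as required.

Equivalently, $\eta$ is the unique differential with poles only over the $X_\alpha$ such that
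$$\text{each }w_i\text{ is regular at each }p_\alpha,\qquad \oint_{A_v}w_{k(v)}\,dx=0\quad(v\in\mathcal A). \tag{5}$$

### 2.3 The refined partition function

Attach a partition $\lambda^v$ to each label, with $\lambda^v=\emptyset$ for colours $0$ and $N$. The box $\square=(i,j)\in\lambda^v$ has position $x_\square=a_v+(i-\frac12)\epsilon_1+(j-\frac12)\epsilon_2$. Define the Nekrasov factor
$$\mathsf N_{vw}(m)=\prod_{\square\in\lambda^v}\operatorname{sh}(x_\square-a_w+m)\prod_{\square'\in\lambda^w}\operatorname{sh}(a_v-x_{\square'}+m)\prod_{\square,\square'}\mathcal G(x_\square-x_{\square'}+m).$$
After cancellation this is the usual arm–leg product of $|\lambda^v|+|\lambda^w|$ factors $\operatorname{sh}$. With $\kappa_k=m_{k-1}-2m_k+m_{k+1}$, put
$$\mu(\lambda)=\prod_{k=1}^{N-1}\ \prod_{\square\text{ of colour }k}\big((-1)^{n_{k-1}+n_k}q_ke^{\kappa_kx_\square}\big)\ \frac{\prod_{k(w)=k(v)+1}\mathsf N_{vw}(0)}{\prod_{k(w)=k(v)}\mathsf N_{vw}(\epsilon)},\qquad Z=\sum_\lambda\mu(\lambda).$$
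This is the K-theoretic Nekrasov function of a linear quiver. It is the form taken by the refined vertex when strips are glued along the preferred direction [IKV, T, AK].

We write $\langle\cdot\rangle$ for the average with weight $\mu/Z$, and $\langle\cdot\,;\dots;\cdot\rangle$ for cumulants. The tautological classes are generated by
$$\mathcal Y_k(x)=T_k^0(x)\prod_{\square\text{ of colour }k}\mathcal G(x-x_\square),\qquad \phi_k=\log\mathcal Y_k=\phi_k^0+\psi_k,\qquad\phi_k^0=\log T^0_k .$$

It remains to add constant maps and curves inside a single strip. Let $C$ be the tridiagonal matrix with $C_{k,k\pm1}=-1$ and $C_{kk}=2\cosh\epsilon\partial$, except that $C_{00}=C_{NN}=\cosh\epsilon\partial$. Put
$$K=\mathsf D^{-1}C=\sum_{r\text{ even}}K^{(r)}\partial^r,\qquad K_{vw}=K_{k(v)k(w)} .$$
Let $L_{vw}=L$ for $v\ne w$, and $L_{vv}=\log S$. The *refined free energy* is
$$F=\sum_{g,s}h^g\epsilon^sF_{g,s}=h\log Z+F^{\rm pert},\qquad F^{\rm pert}=\frac12\sum_{v,w}\big(K_{vw}L_{vw}^{(-2)}\big)(a_v-a_w).$$
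Here $L$ is taken modulo $\pi\mathrm i$, and the double primitives satisfy $L^{(-2)}_{wv}(x)=L_{vw}^{(-2)}(-x)$. Their choice affects only degree $0$ and a constant in degree $2$. In even degree $r\ge4$,
$$F^{\rm pert}_{(r)}=-\frac12\sum_{v,w}K^{(r)}_{vw}\operatorname{Li}_{3-r}(e^{a_v-a_w}),\qquad \operatorname{Li}_{3-r}(1):=\zeta(3-r). \tag{6}$$
For constant maps, and for curves joining parallel outer preferred legs, refined invariants depend on an orientation convention $e^{\pm\epsilon\partial}$. We have taken the average.

### 2.4 Results

**Theorem 1.** *The recursion is well defined on every marked curve. Apart from $W_{0,0,1}$, each $W_{g,s,n}$ is a symmetric rational function on $\tilde\Sigma^n$, holomorphic in $P$. Its poles in $(\tilde\Sigma^\circ)^n$ lie only where $X_\alpha=X_\beta$ and $p_\alpha\ne p_\beta$. At these poles $W_{g,s,n}\,dx_\alpha$ has no residue.*

For functions indexed by colour, define
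$$\{f_1,f_2\}=-\sum_v\frac1{2\pi\mathrm i}\oint_{A_v}(x-a_v)\sum_j\partial f_1(p,j)\;\partial^{-1}f_2(p,j)\,dx .$$
The sum includes the labels of colours $0$ and $N$. For a function of two points, apply $\partial$ to the first argument and $\partial^{-1}$ to the second, and then restrict to the diagonal. Put $W^0=W_{0,0,1}$ and $W^+=W_1-W^0$.

**Theorem 2 (refined remodeling).** *Under the mirror map, the following identities hold. All coefficients of $h^g\epsilon^s$ converge on one polydisc in $q$, independent of $g,s,n$.*

*(a) On the physical sheet,*
$$W_n\big((p_1,j_1),\dots,(p_n,j_n)\big)=h^{1-n}\big\langle\phi_{j_1}(x_1);\dots;\phi_{j_n}(x_n)\big\rangle .$$

*(b) For $0<k<N$, along any path in the physical sheet,*
$$q_k\frac{\partial F}{\partial q_k}=-\int_{X=0}^{X=\infty}\big(W_1(p,k)-\phi_k^0\big)\,dx .$$

*(c) For $2g+s\ge3$, the number $(2-2g-s)F_{g,s}$ is the coefficient of $h^g\epsilon^s$ in*
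$$\tfrac12\{W^0,(K-K^{(0)})W^0\}+\{W^0,KW^+\}+\tfrac12\{W^+,KW^+\}+\tfrac h2\{(1\otimes K)W_2\}.$$

For $N=1$ the geometry is a strip, and (c) gives (6). At $\epsilon=0$ this is the main formula of [BHM], whose $F_g$ is our $(-1)^{g-1}F_{g,0}$.

**Theorem 3 (unrefined limit).** *Let $\omega_{g,n}$ be the differentials of logarithmic topological recursion on a marked curve, with $\omega_{0,1}=\log Y\,dx$ and $\omega_{0,2}=B$. At $\epsilon_1=-\epsilon_2=\hbar$,*
$$\begin{aligned}W_n={}&(-1)^{n-1}\sum_{1\le i_\alpha\le j_\alpha}\prod_\alpha S(\hbar\partial_\alpha)\sum_g\hbar^{2g}\frac{\omega_{g,n}(\pi_{i_1}p_1,\dots,\pi_{i_n}p_n)}{dx_1\cdots dx_n}\\&+\delta_{n,1}\log T_0+\delta_{n,2}\min(j_1,j_2)\,G(x_1-x_2).\end{aligned}$$

Now let $v\ne v'$ have the same colour $k$, with $0<k<N$. Let $U\subset\mathbb C^*$ be a closed topological disc that contains $A_v,A_{v'}$ in its interior and misses the other discs and circles. Take $a_v,a_{v'}$ in one branch of $x$ on $U$.

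Over $U$ the physical sheet extends to a double cover $\tilde U$. Let $\mathcal B\subset\tilde U$ be a loop that passes to the second sheet through the neck $v$ and returns through the neck $v'$. Put $\partial_t=\partial_{a_v}-\partial_{a_{v'}}$, taken at fixed $b$ and $X_\alpha$.

**Theorem 4 (refined special geometry).** *For $n\ge1$,*
$$\partial_tW_n(J)=\oint_{p\in\mathcal B}W_{n+1}(J,(p,k))\,dx .$$
*For $2g+s\ge2$,*
$$\partial_tF_{g,s}=\oint_{\mathcal B}W_{g,s,1}(p,k)\,dx .$$

For the last statement put $\epsilon_2=0$, $\hbar=2\epsilon$ and $\hat Y=e^{\hbar\partial}$. Consider the Weyl-quantized curve
$$\hat P=\sum_k(-1)^k\hat Y^{-k/2}\,\hat T_k\,\hat Y^{-k/2},$$
where $\hat T_k=T_k+O(\epsilon)$ differs from $T_k$ only in coefficients interior to the polygon. Write its WKB solution as $\Psi=\exp(\hbar^{-1}\int\sum_s\epsilon^s\sigma_s)$, with $\sigma_0=\log Y\,dx$.

**Corollary 5 (quantum periods).** *There is a unique choice of the $\hat T_k$ for which all $\sigma_s$ with $s\ge1$ have zero periods over all cycles $\pi_k(A_v-A_{v'})$. For this choice, $\oint_{\pi_k\mathcal B}\sigma_s=\partial_tF_{0,s}$ for every $s\ge2$.*

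## 3. Loop equations for the partition function

Let $V=(V_k)$, with $V_k$ holomorphic near the points $a_v$ of colour $k$. Let $\mu_V$ be $\mu$ multiplied by $e^{V_k(x_\square)}$ for each box of colour $k$. Define $Z(V)$ and $\langle\cdot\rangle_V$ accordingly.

Take $\epsilon_1,\epsilon_2$ small and generic. Induction on the number of boxes gives
$$f_v(x):=\operatorname{sh}(x-a_v)\prod_{\square\in\lambda^v}\mathcal G(x-x_\square)=\frac{\prod_{\square\text{ addable}}\operatorname{sh}(x-x_\square+\epsilon)}{\prod_{\square\text{ removable}}\operatorname{sh}(x-x_\square-\epsilon)} .$$

Add a box at position $c$ to $\lambda^v$, and call the result $\lambda^+$. For $w\ne v$, this multiplies $\mathsf N_{vw}(m)$ by $f_w(c+m)$ and $\mathsf N_{wv}(m)$ by $-f_w(c-m)$. It multiplies $\mathsf N_{vv}(m)$ by $-f_v^{\lambda^+}(c+m)f_v^\lambda(c-m)$. As $m\to\epsilon$, the last factor tends to
$$\operatorname{Res}_{c}f_v^{\lambda^+}(x+\epsilon)\big/\operatorname{Res}_c\big(1/f_v^\lambda(x-\epsilon)\big).$$
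Multiplying these factors gives, with $k=k(v)$,
$$\mu_V(\lambda^+)\operatorname*{Res}_{x=c}\mathcal Y_k^{\lambda^+}(x+\epsilon)=-\mu_V(\lambda)\operatorname*{Res}_{x=c}\frac{e^{V_k(x)}\mathcal Y_{k-1}(x)\mathcal Y_{k+1}(x)}{\mathcal Y_k^\lambda(x-\epsilon)} . \tag{7}$$

**Lemma 6.** *Let $V$ depend holomorphically on $(\epsilon_1,\epsilon_2)$ near $0$ and on any auxiliary parameters. Then every $q$-coefficient of $\mathcal F(V)=h\log Z(V)$ is holomorphic at $\epsilon_1=\epsilon_2=0$, jointly with those parameters.*

*Proof.* Fix $v$ of colour $0<k<N$, and let
$$\hat f(x)=(x-a_v)\prod_{\square\in\lambda^v}\Big(1+\frac h{(x-x_\square)^2-\epsilon^2}\Big).$$
This is $f_v$ with each $\operatorname{sh}z$ replaced by $z$. The sum of its finite residues is $h|\lambda^v|$.

The quotient $\Gamma=\mathcal Y_k/\hat f$ is holomorphic and nonzero near $a_v$. Moreover $\Gamma^{\lambda^+}(c+\epsilon)=c_0\Gamma^\lambda(c+\epsilon)$, where $c_0=S(\epsilon_1)S(\epsilon_2)/S(2\epsilon)$. Divide (7) by this quantity and sum over all pairs $(\lambda,\lambda^+)$:
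$$h\langle|\lambda^v|\rangle_V=-\frac1{2\pi\mathrm i\,c_0}\oint\Big\langle\frac{e^{V_k(x)}\mathcal Y_{k-1}(x)\mathcal Y_{k+1}(x)}{\Gamma(x+\epsilon)\,\mathcal Y_k(x-\epsilon)}\Big\rangle_Vdx .$$
The contour is a small fixed circle around $a_v$.

The averaged expression has the form $q_k\,c_1(x)\prod_\square e^{hV'(x,x_\square)}$, where $c_1$ and $V'$ are holomorphic at $\epsilon_1=\epsilon_2=0$. Its average is
$$q_k\,c_1(x)\exp\frac{\mathcal F(V+hV')-\mathcal F(V)}h .$$
Suppose the lemma holds up to total order $d-1$ in $q$. Apply it to $V+\tau V'$, with $\tau$ and $x$ as auxiliary parameters. The difference quotient is then holomorphic up to order $d-1$. Because of the factor $q_k$, the series $\sum_kq_k\partial_{q_k}\mathcal F=\sum_vh\langle|\lambda^v|\rangle_V$ is holomorphic up to order $d$. This completes the induction. ∎

From now on take $V_j(x)=\sum_{\alpha:\,j_\alpha=j}u_\alpha G(x-x_\alpha)$, with $x_\alpha\in\Omega$. Then $\mu_V=\mu\exp(\sum_\alpha u_\alpha\psi_{j_\alpha}(x_\alpha)/h)$.

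Let $W_n^A$ be the right side of Theorem 2(a). It equals $[u_J]\mathcal F(V)+\delta_{n,1}\phi^0$. By Lemma 6 and the symmetry $\epsilon_1\leftrightarrow\epsilon_2$, it is a power series in $q,h,\epsilon$.

Since $\psi_j=h\sum_\square G(x-x_\square)$, the coefficients of $W_n^A-\delta_{n,1}\phi^0$ have the following properties.

(P) They are symmetric and holomorphic on $\Omega^n$. In each variable they vanish at $X=0,\infty$, have zero period against $dx$ over every $A_v$, and extend holomorphically over the discs of the other colours.

Call $(Q_k)_{0<k<N}$ *admissible* if each $Q_k$ is a rational function of $X$ with the following behaviour:

- its poles in $\mathbb C^*$ lie only at the $X_\alpha$;
- it is $O(X^{\ell_k+1})$ at $0$ and $O(X^{r_k-1})$ at $\infty$.

**Lemma 7.** *Substitute $W^A$ into (2). For $(g,s,n)\ne(0,0,0)$, the family $[h^g\epsilon^s]E_k$ is admissible, order by order in $q$. For $(g,s,n)=(0,0,0)$ it consists of Laurent polynomials supported on $[\ell_k,r_k]$.*

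*Proof.* By the cumulant expansion, $E_k=[u_J]\sum_{|I|=k}\langle\mathcal X_I\rangle_V$, where
$$\mathcal X_I=e^{\sum_\alpha u_\alpha G_I^{j_\alpha}(x-x_\alpha)}\prod_j\mathcal Y_j(x-d_j(I)\epsilon)^{\nu_j(I)} .$$
Suppose $j\in I$ and $j+1\notin I$, with $j<N$. Let $I'$ be $I$ with $j$ replaced by $j+1$, and put $x'=x-(d_j(I)+1)\epsilon$. We have $d_{j\pm1}(I)=d_j(I)+1$ and $d_j(I')=d_j(I)+2$. Hence
$$\frac{\mathcal X_{I'}}{\mathcal X_I}=\frac{e^{V_j(x')}\mathcal Y_{j-1}(x')\mathcal Y_{j+1}(x')}{\mathcal Y_j(x'+\epsilon)\,\mathcal Y_j(x'-\epsilon)} . \tag{8}$$

Only such pairs $I,I'$ have poles in a disc of colour $j$. The factor $\mathcal X_I/\mathcal Y_j(x'+\epsilon)$ is holomorphic there and does not involve the partitions of colour $j$. So the poles cancel in the average, by (7). There are no poles in discs of colours $0,N$, because $\nu_0,\nu_N\ge0$. By Cauchy's formula, the Taylor coefficients in $h,\epsilon$ are also holomorphic in the discs.

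Every $I$ is reached from $\{1,\dots,k\}$ by moves $I\to I'$, and $\mathcal X_{\{1,\dots,k\}}=\mathcal Y_k(x)$. At $X=\infty$ the ratio (8) has order $r_{j-1}-2r_j+r_{j+1}\le0$. Its limit there is independent of $\lambda,u,\epsilon_1,\epsilon_2$. So $\sum_I\mathcal X_I=O(X^{r_k})$, and the coefficient of $X^{r_k}$ is independent of these variables. The same argument applies at $X=0$. ∎

## 4. Proof of Theorem 1 and Theorem 2(a), (b)

For admissible $Q$, put
$$\eta_Q=\frac{\sum_{k=1}^{N-1}(-1)^kQ_kY^{N-k}}{Y\partial_YP}\,dx .$$
This differential has poles only over the $X_\alpha$. Indeed, $dx/(Y\partial_YP)$ is holomorphic on $\Sigma\cap(\mathbb C^*)^2$, and at each puncture the numerator contains only monomials strictly inside the corresponding edge.

Suppose that the right side of (3) equals $Q_k$. Multiply by $(-1)^kY_i^{N-k}$ and sum over $k$. The terms with $w$ sum to $-w_iY_i\partial_YP$, so
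$$w_i\,dx=\rho_i-\pi_i^*\eta_Q. \tag{9}$$
Thus admissibility of (3), together with (5), implies the recursion (4).

**Step 1: leading order.** By Lemma 7, the functions $\exp W^A_{0,0,1}(\cdot,k)$ are the $y_k$ of a polynomial $P$ with $e^{-b_k}T_k=e^{-b_k}T_k^0+O(q)$. By (P) they satisfy (1). The formal solution of (1) is unique, so $P$ is the Taylor series of the mirror map.

**Step 2: induction at large radius.** We prove both theorems together, by induction on $2g+s+n$. Take distinct $p_\alpha$ on the physical sheet. Set (3) equal to an unknown admissible $Q_k$ and divide by $y_k$. On $\Omega$ this gives
$$\sum_{j=1}^{N-1}M_{kj}\,W_{g,s,n+1}((p,j),J)=\frac{Q_k-R_k}{y_k},\qquad M_{kj}=\sum_{|I|=k}\nu_j(I)\frac{T_0Y_I}{y_k}=\delta_{kj}+O(q).$$
The estimate is uniform on $\Omega$. By induction, $R_k/y_k$ is holomorphic in $q$.

Regularity at the $p_\alpha$ says that $Q_k$ and $R_k$ have the same principal parts there. Such admissible $Q_k$ exist because $n_k\ge1$. They are unique up to Laurent polynomials supported strictly between $\ell_k$ and $r_k$.

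The period conditions in (5) form a square linear system for the $\sum_k(n_k-1)$ remaining coefficients of the $e^{-b_k}Q_k$. Its matrix is holomorphic in $q$ and independent of $g,s,J$. At $q=0$ it records the residues of $Q_k\,dx/T_k^0$ at all but one of its $n_k$ possible simple poles. It is therefore invertible.

So there is a unique solution, holomorphic on a polydisc independent of $g,s,J$. By (9) it is the output of (4). By Lemma 7 and (P), $W^A_{g,s,n+1}$ solves the same system over $\mathbb C[[q]]$. The two are therefore equal, which proves (a).

In particular $W_{g,s,n+1}$ is symmetric. Its polar coefficients along the diagonals have zero Taylor series in $q$, so it is regular there. The restrictions to diagonals needed at the next step of (2) therefore exist.

**Step 3: all marked curves.** The outputs of (4) near $p_*$ depend meromorphically on the points and holomorphically on the marked curve. The large radius region is open in $\mathcal M$. So symmetry, regularity on the diagonals and admissibility persist by the identity theorem.

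As a function of its first point, $W_{g,s,n+1}$ is rational on $\tilde\Sigma$. Its poles have bounded order, and lie outside $\tilde\Sigma^\circ$ or over the $X_\alpha$. Multiply it by a high even power of $\prod_{\alpha<\beta}(X_\alpha-X_\beta)$, taken over all $n+1$ points. In the first variable, the product lies in a fixed finite-dimensional space $\mathcal L$ of rational functions regular on $\tilde\Sigma^\circ$. By symmetry this holds in each variable, so the product lies in $\mathcal L^{\otimes(n+1)}$. This proves rationality and the location of the poles.

**Step 4: no residues.** Evaluate (4) at a point $p_0$ on any sheet. Let $p_1$ run over a small circle $c$ around a point near $p_*$ with the same $X$ as $p_0$. We show that the integral against $dx_1$ vanishes.

Each term of $\rho_l(p;J)$ has exactly one factor depending on $p_1$. That factor comes from $G$ or from an earlier $W$. By induction, $\oint_c\rho_l(p;J)\,dx_1=0$ whenever $X(p)$ is not on the projection of $c$. This disposes of every term of (4) except the residue at $p=p_1$.

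Write that residue as the difference of the integrals over two fixed circles, one just outside $c$ and one just inside. Integrating first over $p_1$ gives zero. Symmetry and analytic continuation finish the proof of Theorem 1.

Finally, $\int_{X=0}^{X=\infty}G\,dx=-1$. Hence $-\int\langle\psi_k\rangle dx$ is $h$ times the mean number of boxes of colour $k$, which is $q_k\partial_{q_k}F$. This proves (b). ∎

## 5. Proof of Theorem 2(c)

Define
$$\delta_v(f)=f(a_v)-h\sum_{\square\in\lambda^v}(\mathsf Df'')(x_\square)=\frac1{2\pi\mathrm i}\oint_{A_v}f\,d\phi_{k(v)} .$$
This is the signed sum of the values of $f$ at the zeros and poles of $f_v$. In particular $\phi_k=b_k+m_kx+\sum_{k(v)=k}\delta_vL(x-\cdot)$.

Expanding both factors $\delta$ gives, for $v\ne w$,
$$(\delta_v\otimes\delta_w)\,\mathsf D^{-1}L^{(-2)}(x-x'+m)=\mathsf D^{-1}L^{(-2)}(a_v-a_w+m)-h\log\mathsf N_{vw}(m).$$
For $v=w$ and $m=\epsilon$, the same holds with $\log S$ in place of $L$ and $\mathsf N_{vv}(\epsilon)/H_v$ in place of $\mathsf N_{vw}(m)$. Here $H_v$ is the product of the $2|\lambda^v|$ linear forms in $\epsilon_1,\epsilon_2$ that occur as arguments in $\mathsf N_{vv}(\epsilon)$. Summing over pairs,
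$$h\log\mu+F^{\rm pert}\equiv\frac12\sum_{v,w}(\delta_v\otimes\delta_w)K_{vw}L_{vw}^{(-2)}(x-x')+h\sum_v\Big(\kappa_{k(v)}\sum_{\square\in\lambda^v}x_\square-\log H_v\Big). \tag{10}$$
This holds modulo $h$ times a quantity independent of $a,\epsilon_1,\epsilon_2$.

Put $e_{v,m}=\delta_v((x-a_v)^m)/m!$, which has degree $m$. The first values are
$$e_{v,0}=1,\qquad e_{v,1}=0,\qquad e_{v,2}=-h|\lambda^v|,\qquad e_{v,3}=-h\sum_\square(x_\square-a_v).$$
Let $\mathsf E=\epsilon_1\partial_{\epsilon_1}+\epsilon_2\partial_{\epsilon_2}$. Applying $2-\mathsf E$ to (10) gives
$$-\frac12\sum_{v,w,m,m',r}(-1)^{m'}e_{v,m}e_{w,m'}K_{vw}^{(r)}\,\tau\,L_{vw}^{(\tau)}(a_v-a_w)+\sum_v(\kappa_{k(v)}e_{v,3}-2e_{v,2}), \tag{11}$$
where $\tau=m+m'+r-2$.

For holomorphic $f$ and $m\ge1$, the residue of $xL^{(m)}(x)f(x)$ at $0$ is $(-1)^{m-1}(m-1)f^{(m-2)}(0)$. Write $L_v=L(x-a_v)$. For $m\ge0$, $m'\ge2$ and $\tau=m+m'-2$, the scalar pairing is therefore
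$$\{L_v^{(m)},L_w^{(m')}\}=-(-1)^m\tau L_{vw}^{(\tau)}(a_v-a_w)-\delta_{v,w}\delta_{\tau,0},\qquad\{x,L_w^{(m')}\}=\delta_{m',3}. \tag{12}$$
The constants of integration in $\partial^{-1}$ do not contribute. The pairing is symmetric when $m,m'\ge2$, and an even number of derivatives may be moved between its arguments whenever both sides are defined.

Now insert $\delta_vL(x-\cdot)=\sum_m(-1)^me_{v,m}L_v^{(m)}$ and use $\sum_jm_jK^{(0)}_{jk}=-\kappa_k$. By (12), the expression (11) equals
$$\tfrac12\{\phi^0,(K-K^{(0)})\phi^0\}+\{\phi^0,K\psi\}+\tfrac12\{\psi,K\psi\},$$
up to terms of degree at most $2$ that are independent of $\lambda$.

The average of (11) is $(2-\mathsf E)F$. By (a), $\langle\psi\rangle=(W^0-\phi^0)+W^+$ and $\langle\psi\otimes\psi\rangle=\langle\psi\rangle^{\otimes2}+hW_2$. Substituting and using the symmetry of the pairing gives the expression in (c), up to terms of degree at most $2$. ∎

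## 6. Proof of Theorem 3

Introduce a formal field $\varphi$ on $\Sigma$ with cumulants
$$\langle\varphi(z_1);\dots;\varphi(z_n)\rangle=\prod_\alpha S(\hbar\partial_\alpha)\sum_g\hbar^{2g-2+2n}\frac{\omega_{g,n}}{dx_1\cdots dx_n}.$$
In ${:}e^{\varphi(z)}{:}$, subtract $\hbar^2G$ from the two-point cumulant before restricting to the diagonal. We use three known facts.

1. The $\omega_{g,n}$ are symmetric, satisfy the linear loop equation, and have zero $A$-periods for $(g,n)\ne(0,1)$ [ABDKS1, §2].
2. The stable $\omega_{g,n}$ have poles only at ramification points, with one exception. At the zeros and poles of $Y$ over $\mathbb C^*$, the series $\sum_g\hbar^{2g}\omega_{g,1}$ has the singular part of $S(\hbar\partial)^{-1}\log Y\,dx$ [ABDKS1, §2].
3. At a simple ramification point with involution $\sigma$, the function
$$\big\langle\big({:}e^{\varphi(z)}{:}+{:}e^{\varphi(\sigma z)}{:}\big)\varphi(z_1)\cdots\varphi(z_n)\big\rangle$$
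is regular in $z$. These are the higher loop equations, which follow from the linear and quadratic ones [ABDKS2, §4]. In the notation of that paper, they are the equations for $e^{uy}\mathcal W_n$ at $u=1$. Our subtraction differs from theirs by a constant factor.

Let $\tilde W$ be the right side of Theorem 3. It is regular on the diagonals and satisfies the period conditions in (5).

If one colour is $N$, each coefficient other than $\tilde W_{0,0,1}$ gives a differential on $\mathbb P^1$ in that variable. It is holomorphic by facts 1 and 2, and because the trace of $B$ is $dx\,dx'/\operatorname{sh}^2(x-x')$. So it vanishes, as required. By (9), it remains to check admissibility.

At $\epsilon=0$ we have $G_I^j=(\min(k,j)-|I\cap\{1,\dots,j\}|)\,G$. Put $\Phi=h^{-1}\sum_\alpha u_\alpha\sum_{i\le j_\alpha}\varphi(\pi_ip_\alpha)$. Substituting $\tilde W$ into (2) gives
$$E_k=[u_J]\;e^{\sum_\alpha u_\alpha\min(k,j_\alpha)G(x-x_\alpha)}\;T_0\sum_{|I|=k}\frac{\big\langle e^\Phi\prod_{i\in I}{:}e^{\varphi(\pi_ip)}{:}\big\rangle}{\langle e^\Phi\rangle}.$$
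This is symmetric in the roots, so its coefficients are rational in $X$.

At a branch point two sheets meet. Terms containing exactly one of them combine into regular functions by fact 3. Terms containing both are regular by the linear loop equation. Terms containing neither are regular.

At a zero of $T_0T_N$, fact 2 shows that each term is $T_0Y_I$ times a regular function. The function $T_0Y_I$ is itself regular there.

At $X=\infty$ we have $T_0Y_I=O(X^{r_k})$. Every nonconstant term in the expansion of the exponential has an extra factor $O(X^{-1})$. The point $X=0$ is treated in the same way. This proves admissibility. ∎

## 7. Proof of Theorem 4

Put $\dot W_n(J)=\oint_{\mathcal B}W_{n+1}(J,(p,k))\,dx$ for $n\ge1$. By Theorem 1 the contour can be moved across the points over the $X_\alpha$. So $\dot W_n$ is well defined, and its poles lie in the same places as those of $W_n$.

For the same reason, the periods of $W_n$ over the $A_w$ vanish for $n\ge2$ wherever the other points lie.

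**Step 1: $\dot W_n=\gamma\,\partial_tW_n$ for a scalar series $\gamma$.** Put
$$\gamma=-\frac1{2\pi\mathrm i}\oint_{A_v}\dot W_1(p,k)\,dx,\qquad\Theta_n=\dot W_n-\gamma\,\partial_tW_n .$$

Integrate $E_j(p;J,(p',k))$ over $p'\in\mathcal B$. The explicit $G$ term integrates to zero. The result is the derivative of $E_j(p;J)$ in the direction $\dot W$, and its coefficients are admissible.

The coefficients of $\partial_tE_j$ are admissible too. This includes $\partial_tT_j$: by (8), the two extreme coefficients of $T_j$ depend on the $a_w$ only through their sums over each colour.

Suppose all coefficients of $\Theta$ with smaller $2g+s+n$ vanish. The computation giving (9) shows that the successive colour differences of $\Theta_{g,s,n}\,dx_1$ are $-\pi_i^*\eta_Q$ for some admissible $Q$. Regularity on the diagonals makes $\eta_Q$ holomorphic. Since $\pi_iA_w$ bounds a disc for $i<k(w)$, it suffices to show that $\Theta_{g,s,n}$ has zero period over each $A_w$ in colour $k(w)$.

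Let $n=1$. For $w\ne v,v'$ the period vanishes by Fubini's theorem. So does the period over $\partial U$, which is homologous to $A_v+A_{v'}$. For $w=v$ it vanishes by the choice of $\gamma$, because $\oint_{A_v}\partial_tW_1(p,k)\,dx=-2\pi\mathrm i$.

Let $n\ge2$. By symmetry, $\Theta_{g,s,n}$ has the same form in its second variable. So it suffices to show that its double $A$-periods vanish. This is clear for $\partial_tW_n$. For $\dot W_n$, choose the two circles disjoint. Cut $\mathcal B$ into arcs, with endpoints off the circles, so that the projection of each arc meets at most one circle. Each arc contributes zero, as we see by integrating first over a circle that it misses. Hence $\Theta=0$.

The leading term of $\gamma$ is $1$. Indeed, by Theorem 3, $W_{0,0,2}$ has polar part $(x-x')^{-2}$ in colours $(k,k)$ when its points lie on opposite sheets of $\tilde U$. Only the arc on which $\mathcal B$ crosses $A_v$ outwards on the second sheet contributes. The polar part integrates along this arc to $(x-x_{\rm out})^{-1}-(x-x_{\rm in})^{-1}$, whose period is $-2\pi\mathrm i$.

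**Step 2: a scaling identity.** For any constant $c$, put
$$\mathsf V=\mathsf E+(a_v-c)\partial_{a_v}+(a_{v'}-c)\partial_{a_{v'}} .$$
Call a function of $\lambda$ *outer* if it is a sum of a constant and of single and double integrals of the $d\phi_j$ over $\partial U$ and the $A_w$ with $w\ne v,v'$. The constant and the kernels must be independent of $a_v,a_{v'}$. We claim:

- $(\mathsf V-2)(h\log\mu+F^{\rm pert})$ is an outer function $\mathcal Q$, plus a term of degree $0$ independent of $\lambda$;
- $\mathcal R(x)=(\mathsf V+(x-c)\partial)\phi_k(x)$ is outer, and is holomorphic for $x$ inside $U$.

Put $c_w=c$ for $w=v,v'$, and $c_w=a_w$ otherwise. The points of $\delta_w$ are $a_w$ plus linear forms in $\epsilon_1,\epsilon_2$. So $\mathsf V$ moves them by the vector field $(x-c_w)\partial$. Also, $\delta_U=\delta_v+\delta_{v'}$ is an integral over $\partial U$.

Apply $\mathsf V-2$ to (10). Pairs with at most one label in $\{v,v'\}$ give outer functions, if we use one branch of $L^{(-2)}$ on each $U\times D_w$. The $\kappa$ term of a label $w$ gives
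$$\tfrac16\kappa_{k(w)}\big((a_w-c_w)^3-\delta_w(x-c_w)^3\big),$$
and the sum of these has the claimed form.

It remains to treat pairs within $\{v,v'\}$. Let $M(z)$ be the even function with $M''=zL'$ and $M(0)=0$. Then $M(x-x')$ is holomorphic on $U\times U$. With suitable primitives,
$$(z\partial_z-2)L^{(-2)}=M,\qquad(z\partial_z-2)(\log S)^{(-2)}=M-z^2/2 .$$
The operator $K$ commutes with $\mathsf E+z\partial_z$. For $w=v,v'$, the term $-z^2/2$ contributes $-2e_{w,2}$ plus a constant, while $-h\log H_w$ contributes $2e_{w,2}$. So these pairs give $\frac12(\delta_U\otimes\delta_U)K_{kk}M(x-x')$ plus a constant. This proves the first claim.

The second claim follows from
$$\mathcal R(x)=m_k(x-c)+\sum_{k(w)=k}\delta_w\big[(x-c-x'+c_w)L'(x-x')\big],$$
where $\delta_w$ acts on $x'$.

Now apply $\mathsf V$ to the cumulants, with all colours equal to $k$. Write $\mathsf x_\alpha=(x_\alpha-c)\partial_\alpha$ and $\phi^{[\alpha]}=\phi_k(x_\alpha)$. We obtain
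$$\begin{aligned}(\mathsf V-2)F&=\langle\mathcal Q\rangle\quad\text{in positive degree},\\(\mathsf V+\mathsf x_1)W_1&=h^{-1}\langle\mathcal Q;\phi^{[1]}\rangle+\langle\mathcal R(x_1)\rangle,\\(\mathsf V+2+\mathsf x_1+\mathsf x_2)W_2&=h^{-2}\langle\mathcal Q;\phi^{[1]};\phi^{[2]}\rangle+h^{-1}\langle\mathcal R(x_1);\phi^{[2]}\rangle+h^{-1}\langle\phi^{[1]};\mathcal R(x_2)\rangle.\end{aligned} \tag{13}$$
The right sides are contour integrals of polynomials in the $W$'s. No contour enters the interior of $U$, so the identities continue analytically to $\tilde U$.

**Step 3: integration over $\mathcal B$.** On polynomials in the $W$'s, adding an argument $h^{-1}\phi_k(x)$ to a cumulant acts as the derivation $W_n\mapsto W_{n+1}(\cdot,(p,k))$. By Step 1, its integral over $\mathcal B$ is $\gamma\partial_t$, since outer kernels do not depend on $a_v,a_{v'}$.

A term with $\mathcal R$ in the integration variable is holomorphic in $U$ and integrates to zero. We also have $\oint\mathsf xf\,dx=-\oint f\,dx$ and $\partial_t\mathsf V=(\mathsf V+1)\partial_t$.

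Integrate the third line of (13) in $p_2$ and compare with the second line:
$$(\mathsf V+1+\mathsf x_1)(\gamma\,\partial_tW_1)=\gamma\,(\mathsf V+1+\mathsf x_1)\partial_tW_1 .$$
Thus $\mathsf V\gamma=0$ for every $c$. It follows that
$$\gamma_{g,s}=c_{g,s}\,(a_v-a_{v'})^{-2g-s},$$
with $c_{g,s}$ independent of $a_v,a_{v'}$.

**Step 4: monodromy.** Keep $q$ small and fixed. Move $a_v$ to $a_v+4\pi\mathrm i$, avoiding the other $a_w$ on the cylinder. The curve, the $W$'s and $A_v$ return to themselves, while $\mathcal B$ becomes another class in $H_1(\tilde\Sigma^\circ)$.

Since $\gamma_{g,s}$ is linear in this class, its repeated continuations span a finite-dimensional space. But for $m\ge1$, the functions $(z+4\pi\mathrm i\,l)^{-m}$, $l\in\mathbb Z$, are linearly independent. So $c_{g,s}=0$ for $(g,s)\ne(0,0)$. Hence $\gamma=1$, which proves the first formula.

Next integrate the second line of (13) and compare with the first. In positive degree,
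$$(\mathsf V-1)\Big(\oint_{\mathcal B}W_1\,dx-\partial_tF\Big)=0 .$$
So the coefficient of $h^g\epsilon^s$ in the bracket is $c'_{g,s}(a_v-a_{v'})^{1-2g-s}$. For $2g+s\ge2$, the function $\partial_tF_{g,s}$ is invariant under $a_v\mapsto a_v+4\pi\mathrm i$. The same monodromy argument gives $c'_{g,s}=0$. ∎

### Proof of Corollary 5

Set $h=0$ and $\hat T_k=E_k(p;\emptyset)$. By admissibility, $\hat T_k$ differs from $T_k$ only in interior coefficients. Put $\hat y_j=\exp W_1(\cdot,j)$ and
$$\mathsf Y_i(x)=\frac{\hat y_i(x+(2-i)\epsilon)}{\hat y_{i-1}(x+(1-i)\epsilon)} .$$
Since $d_j(I)=j+|I|-2|I\cap\{1,\dots,j\}|$, expanding the following product and comparing with (2) gives
$$\hat P=(1-\hat Y^{-1}\mathsf Y_N)\cdots(1-\hat Y^{-1}\mathsf Y_1)\,T_0 .$$

Take $\Psi$ on the $k$th sheet. Applying $T_0$ and the first $k-1$ factors gives $f\Psi$, where $f=T_0\prod_{i<k}(1-Y_i/Y_k)+O(\epsilon)$ has rational coefficients. The factors of index greater than $k$ are invertible on such expressions. So the $k$th factor kills $f\Psi$, and
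$$\hbar\,d\log\Psi=\frac{\hbar\partial}{e^{\hbar\partial}-1}\log\mathsf Y_k\,dx-\hbar\,d\log f .$$

Counting winding numbers shows that $\sigma_1$ has period $2\pi\mathrm i(k-1)$ over $\pi_kA_v$, for every $v$ of colour $k$. For $s\ge2$, up to the differential of a rational function,
$$\pi_k^*\sigma_s=\big(W_{0,s,1}(p,k)-W_{0,s,1}(p,k-1)\big)\,dx .$$
Its $A$-periods vanish. The second term is holomorphic in $x\in U$, by (P) and the maximum principle. So Theorem 4 gives the stated $\mathcal B$-period.

Finally, changing the $\hat T_k$ at order $\epsilon^s$ by $Q$ changes $\sigma_s$ by the holomorphic differential $-\eta_Q$. The cycles $\pi_kA_v$ of one colour sum to zero in homology. So if the periods of $\eta_Q$ over their differences vanish, then $\eta_Q=0$. This proves uniqueness. ∎
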